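\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{\textbf{#1}}}

\title{Global exact controllability of an inextensible string in arbitrarily short time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the exact boundary controllability problem for the nonlinear heavy chain, an inextensible string in $\R^3$ with one free end. By moving the other end, one can steer any smooth state to any other in any prescribed time, with the string under positive tension throughout. No restriction is placed on the shapes or velocities. This takes the motion-planning theory of Petit and Rouchon [SIAM J. Control Optim. 40 (2001), 475--495] beyond the small-angle approximation.

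A rapidly increasing tension turns the equations into an overdamped flow. For this flow we construct, to arbitrary order, a whirling front that travels along the string and erases its shape. A monotonicity estimate then produces a true solution close to the approximate one.

We also prove local exact controllability by small horizontal motions in every time $T>4\sqrt{L/g}$, where $L$ is the length and $g$ the gravitational acceleration. For small motions this threshold is sharp.
\end{abstract}
\tableofcontents

\section{Introduction}

The purpose of this paper is to pass from the linear theory of \cite{PR} to the exact equations of a hanging string, and to show that these equations are globally controllable from one end.

Normalize the length, density and gravitational acceleration to one. Let $s\in[0,1]$ be arc length measured from the free end. The position $X(t,s)\in\R^3$ and the tension $\tau(t,s)$ satisfy
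\begin{equation}\label{eq:string}
\begin{cases}
X_{tt}=(\tau X_s)_s-e_3,\qquad |X_s|=1,&\text{in }(0,T)\times(0,1),\\
\tau(t,0)=0,\qquad X(t,1)=U(t),&\text{in }(0,T),
\end{cases}
\end{equation}
where $U$ is the control. The vertical equilibrium is $X=(s-1)e_3$, $\tau=s$. After linearization about it, each horizontal displacement solves $u_{tt}=(su_s)_s$. Petit and Rouchon parametrized the solutions of this equation by the motion of the free end.

\begin{theorem}[Petit--Rouchon \cite{PR}]
For every smooth function $y$,
\[
u(t,s)=\frac1{2\pi}\int_{-\pi}^{\pi}y(t+2\sqrt s\sin\alpha)\dd\alpha
\]
solves $u_{tt}=(su_s)_s$ with $u(t,0)=y(t)$. In particular, any two constant equilibria of the linearized equation can be joined in any time $T>4$.
\end{theorem}

To our knowledge, exact controllability of \eqref{eq:string} itself has remained open. The equation degenerates at the free end, and its principal coefficient $\tau$ is a Lagrange multiplier that depends nonlocally on the state. For large data there is a further difficulty. Pulling on a string tightens its loops, and numerical evidence indicates that loops can collapse to kinks in finite time \cite{TZN}; see also \cite[Section~1]{Preston}. The control must undo an arbitrary shape before this happens.

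We use the nonlocality of the tension to our advantage. If the tension increases fast enough, the string behaves, in a new time variable, like the overdamped string of Shi and Vorotnikov \cite{SV}. In this regime we whirl the upper part of the string. A thin front separates the whirling part from a lower part that hardly feels it. The front can be moved almost to the free end before the lower part has time to deform, and then withdrawn so that it leaves a straight string behind. A local control theorem removes the remaining error.

To state the results, we identify a function of $s\in[0,1]$ with a radial function on
\[
B:=\{\xi\in\R^4:|\xi|<2\},\qquad r=|\xi|,\quad s=r^2/4,
\]
and set $\HH^j:=H^j_{\rm rad}(B)\times H^{j-1}_{\rm rad}(B)$. A \emph{state} is a pair $(X_0,X_1)$ with
\[
(X_0',X_1')\in\HH^5,\qquad |X_0'|=1,\qquad X_0'\cdot X_1'=0 .
\]
Distances between states are measured by the norm $|X_0(0)|+|X_1(0)|+\|(X_0',X_1')\|_{\HH^5}$. A state is \emph{smooth} if $X_0,X_1\in C^\infty([0,1])$.

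A \emph{regular trajectory} on a compact interval $I$ is a solution of \eqref{eq:string} such that $(X,X_t)$ is continuous in this norm and
\begin{equation}\label{eq:sigma-class}
\sigma:=\tau/s\in C(I;H^6(B))\cap C^1(I;H^5(B)),\qquad \inf\sigma>0 .
\end{equation}
Such a solution is classical. A \emph{trajectory} is a finite concatenation of regular trajectories whose states agree at the junctions. Its control $U$ is $C^1$ and piecewise $C^2$, and it determines the trajectory from the initial state (Appendix~\ref{app:unique}).

\begin{theorem}\label{thm:global}
Let $T>0$, and let $(X_0,X_1)$ and $(X_0^T,X_1^T)$ be smooth states. There is a trajectory of \eqref{eq:string} on $[0,T]$ with
\[
(X,X_t)(0)=(X_0,X_1),\qquad (X,X_t)(T)=(X_0^T,X_1^T).
\]
\end{theorem}

In \cite{PR} the string hangs from a trolley that moves horizontally. For small motions of this kind, the linear minimal time persists.

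\begin{theorem}\label{thm:local}
Let $T>4$. There are $C,\delta_1>0$ with the following property. Consider two states at distance at most $\delta\le\delta_1$ from the vertical equilibrium, whose upper ends have height zero and zero vertical velocity. They are joined by a regular trajectory on $[0,T]$ which stays within $C\delta$ of the equilibrium and satisfies
\[
U\cdot e_3\equiv0,\qquad |\sigma-1|\le C\delta .
\]
Conversely, for any $T>0$, a trajectory on $[0,T]$ from the vertical equilibrium to a nonzero horizontal translate of it satisfies $\sup\sigma>16/T^2$. Thus the first assertion fails for $T<4$.
\end{theorem}

\begin{remark}
The two theorems are compatible because transverse waves travel at speed $\sqrt\tau$, and the tensions in Theorem~\ref{thm:global} are very large. We do not estimate the cost of these controls. As usual for \eqref{eq:string}, the string is allowed to pass through itself. The proof of Theorem~\ref{thm:global} applies unchanged without gravity.
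\end{remark}

\begin{remark}
The whirling motion uses all three dimensions, even for planar data. We do not know whether Theorem~\ref{thm:global} holds for a string confined to a plane. The case $T=4$ of Theorem~\ref{thm:local} is also not decided here.
\end{remark}

\subsection{Related results}

Murray \cite{Murray} proved flatness for a cable modelled by finitely many pendulums. Kn\"uppel and Woittennek \cite{KW} designed open-loop controls for a quasilinear rope model by the method of characteristics. Recent work includes backstepping stabilization of the linear chain without load \cite{Krstic} and numerical predictive control of an elastic cable \cite{Rapuano}. Local exact controllability of nondegenerate quasilinear wave equations is proved in \cite{LiYu,ZhouLei}. None of these results gives exact controllability of \eqref{eq:string}.

With a fixed upper end, local well-posedness was proved by Preston \cite{Preston} without gravity and by Iguchi and Takayama \cite{IT1,IT2} with gravity. The latter authors relate their weighted spaces to radial functions on a disc, and our identification with $\R^4$ is a variant of this device. Uniformly rotating strings go back to Kolodner \cite{Kolodner}; see \cite{Pham} for their use in manipulation.

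The string is a one-dimensional analogue of an ideal fluid, with the tension in place of the pressure. In this analogy, Theorem~\ref{thm:global} corresponds to the theorems of Coron \cite{Coron} and Glass \cite{Glass} for the Euler equations. The use of a large auxiliary motion together with time scaling comes from Coron's return method. Combining a high-order layer expansion with a weak stability estimate is familiar from interface problems \cite{dMS}. Our linear control argument follows Russell's extension method \cite{Russell}.

\paragraph{Organization of the paper.}
Section~\ref{sec:reduction} rewrites \eqref{eq:string} as a radial system on $B$. Section~\ref{sec:main} deduces Theorem~\ref{thm:global} from three propositions. Section~\ref{sec:front} constructs the whirling front, and Section~\ref{sec:shadow} proves the stability estimate. Appendix~\ref{app:local} treats local control and proves Theorem~\ref{thm:local}. Appendix~\ref{app:unique} proves uniqueness.

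\paragraph{Notation.}
The operators $\nabla$ and $\Delta$ act on $\xi\in\R^4$. We write $\|\cdot\|_j$ for the norm of $H^j(\R^4)$, and $\HH^j(\R^4)$ for the analogue of $\HH^j$ on the whole space. For $p\in\R^3\setminus\{0\}$ we set $\widehat p:=p/|p|$. We put $Jv:=e_3\times v$ and identify the horizontal plane with $\mathbb C$, so that $J$ acts on it as multiplication by $i$. Finally, $\chi:\R\to[0,1]$ is a fixed smooth function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\section{Exact radial reduction}\label{sec:reduction}

\paragraph{The equation for the tangent.}
For functions of $s=r^2/4$ we have $\Delta f=(sf)_{ss}$ and $|\nabla f|^2=s|f_s|^2$. Set $n=X_s$, $\sigma=\tau/s$ and $y(t)=X(t,0)$. Differentiating \eqref{eq:string} in $s$, and evaluating it at $s=0$, gives respectively
\begin{gather}
n_{tt}=\Delta(\sigma n),\qquad |n|=1\qquad\text{in }B,\label{eq:n}\\
y''=(\sigma n)(t,0)-e_3 .\label{eq:y}
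\end{gather}
Conversely, if these equations hold, then $X=y+\int_0^sn$ solves \eqref{eq:string} with $U:=X(\cdot,1)$, and
\begin{equation}\label{eq:U}
U''+e_3=(1+\partial_r)(\sigma n)\big|_{r=2}.
\end{equation}
It therefore suffices to construct solutions of \eqref{eq:n} with no boundary condition. We call a solution \emph{regular} if $(n,n_t)$ is continuous in $\HH^5$ and \eqref{eq:sigma-class} holds. The scalar product of \eqref{eq:n} with $n$ is the tension equation
\begin{equation}\label{eq:tension}
\Delta\sigma=|\nabla n|^2\sigma-|n_t|^2 .
\end{equation}

\paragraph{Changes of time.}
Equation \eqref{eq:n} is invariant under rotations of $\R^3$, under time reversal, and under the scaling
\begin{equation}\label{eq:scaling}
(n,\sigma)(t)\longmapsto\bigl(n(\lambda t),\lambda^2\sigma(\lambda t)\bigr).
\end{equation}
A nonlinear change of time produces damping. Suppose that
\begin{equation}\label{eq:damped}
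\varepsilon n_{\theta\theta}+n_\theta=\Delta(\sigma n),\qquad |n|=1,\qquad 0\le\theta\le2,
\end{equation}
and put $t=\varepsilon(1-e^{-\theta/\varepsilon})$. Then
\begin{equation}\label{eq:timechange}
n_t=e^{\theta/\varepsilon}n_\theta,\qquad
n_{tt}=\Delta\bigl(\varepsilon^{-1}e^{2\theta/\varepsilon}\sigma n\bigr).
\end{equation}
Thus a regular solution of \eqref{eq:damped} gives a regular solution of \eqref{eq:n} with the same initial data and the same final value of $n$, on a time interval shorter than $\varepsilon$.

\section{Reduction to local control and approximate straightening}\label{sec:main}

The first ingredient is a local result, proved in Appendix~\ref{app:local}.

\begin{proposition}[Local control]\label{prop:local}
Let $T>4$. There are $\delta_0,C>0$ with the following property. Let $W_0,W_T\in\HH^5$ be $\R^2$-valued, let $\alpha,\beta\in\R^2$, and suppose that
\[
\delta:=\|W_0\|_{\HH^5}+\|W_T\|_{\HH^5}+|\alpha|+|\beta|\le\delta_0 .
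\]
Then \eqref{eq:n} has a regular solution $n=(w,\sqrt{1-|w|^2})$ on $[0,T]$ such that
\begin{gather}
(w,w_t)(0)=W_0,\qquad (w,w_t)(T)=W_T,\notag\\
\int_0^T(\sigma w)(t,0)\dd t=\alpha,\qquad \int_0^Tt\,(\sigma w)(t,0)\dd t=\beta,\notag\\
(1+\partial_r)(\sigma n\cdot e_3)\big|_{r=2}=1,\label{eq:robin}
\end{gather}
and $\|(w,w_t)\|_{\HH^5}+\|\sigma-1\|_{H^6(B)}\le C\delta$ on $[0,T]$.
\end{proposition}

The main ingredient says that the overdamped equation, which is \eqref{eq:damped} with $\varepsilon=0$, straightens any shape up to an arbitrarily small residual.

\begin{proposition}[Approximate straightening]\label{prop:front}
Let $n_0\in C^\infty([0,1];\mathbb S^2)$ and $A>0$. For every sufficiently large $\Lambda$ there are smooth functions $(\tilde n,\tilde\sigma)$ of $(\theta,s)\in[0,2]^2$ with
\begin{equation}\label{eq:approx}
|\tilde n|=1,\quad \tilde\sigma\ge\Lambda^{-1},\quad
\|(\tilde n,\tilde\sigma)\|_{C^8}\le\Lambda,\quad
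\|\tilde n_\theta-\Delta(\tilde\sigma\tilde n)\|_{C^8}\le\Lambda^{-A},
\end{equation}
such that $\tilde n(0,\cdot)=n_0$ on $[0,1]$ and $\tilde n(2,\cdot)=e_3$.
\end{proposition}

Gronwall's inequality would amplify this residual by a factor exponential in $\Lambda$. The next result shows that the loss is only polynomial.

\begin{proposition}[Stability]\label{prop:shadow}
There is an absolute constant $A$ such that the following holds for all sufficiently large $\Lambda$. Let $(\tilde n,\tilde\sigma)$ be smooth and satisfy \eqref{eq:approx}. Let $n_1\in C^\infty([0,1];\R^3)$ satisfy $n_1\cdot\tilde n(0,\cdot)=0$ and $\|n_1\|_{C^4}\le\Lambda$. Then \eqref{eq:damped}, with $\varepsilon=\Lambda^{-A}$, has a regular solution on $B$ with
\[
(n,n_\theta)(0)=(\tilde n(0),n_1),\qquad \|n(2)-\tilde n(2)\|_{H^5(B)}\le\Lambda^{-1}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
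For Cauchy data of \eqref{eq:n}, write $Z\rightsquigarrow Z'$ if $Z$ can be joined to $Z'$ in arbitrarily short time by a finite concatenation of regular solutions. This relation is transitive.

\step{Step 1: Nearly straight strings.}
Suppose that $n_0$ is sufficiently close to $e_3$ in $H^5(B)$, and let $n_1\in H^4_{\rm rad}(B)$ be any field orthogonal to $n_0$. For large $\lambda$, Proposition~\ref{prop:local} joins $(n_0,n_1/\lambda)$ to $(e_3,0)$ in time $5$. By \eqref{eq:scaling}, $(n_0,n_1)\rightsquigarrow(e_3,0)$. Rotating this statement and applying it finitely many times gives $(e,0)\rightsquigarrow(e',0)$ for all $e,e'\in\mathbb S^2$.

\step{Step 2: Arbitrary shapes.}
Let $(n_0,n_1)$ be smooth Cauchy data. Propositions~\ref{prop:front} and~\ref{prop:shadow}, together with \eqref{eq:timechange}, bring $n$ within $\Lambda^{-1}$ of $e_3$ in time less than $\Lambda^{-A}$. By Step~1, $(n_0,n_1)\rightsquigarrow(e_3,0)$. Applying this to $(n_0,-n_1)$ and reversing time gives $(e_3,0)\rightsquigarrow(n_0,n_1)$.

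\step{Step 3: Position and velocity of the free end.}
Join the Cauchy data of the initial and final tangents in total time less than $T$, passing successively through the nine pairs $(e,0)$ with
\[
e=e_1,\,-e_1,\,e_1,\quad e_2,\,-e_2,\,e_2,\quad e_3,\,-e_3,\,e_3 .
\]
Use the remaining time to pause at each of these pairs. During a pause, $n\equiv e$ solves \eqref{eq:n} with any constant $\sigma>0$.

Consider the three pauses associated with $e_i$, with midpoints $t_1<t_2<t_3$. Let $b_1,b_2,b_3>0$ be their lengths multiplied by the chosen values of $\sigma$. By \eqref{eq:y}, they affect only the $i$th components of $(y'(T),y(T))$, to which they add
\[
b_1(1,T-t_1)-b_2(1,T-t_2)+b_3(1,T-t_3).
\]
This linear map from $\R^3$ to $\R^2$ is onto. Its kernel contains a vector with positive entries, because $t_2$ lies between $t_1$ and $t_3$. Hence it maps $(0,\infty)^3$ onto $\R^2$, and we can give $y(T)$ and $y'(T)$ their prescribed values.
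\end{proof}

\section{Proof of the straightening proposition}\label{sec:front}

In terms of the contact force $p=s\sigma n$, the overdamped equation reads
\[
\Res[p]:=p_{ss}-\partial_\theta\widehat p=0 .
\]
We first find a rotating solution and study the linearization about it. We then construct the solution ahead of the front and match the two.

\subsection{The rotating profile}

The function
\[
P_0(z,\varphi):=e^{\varphi J}(F(z),1),\qquad F:\R\to\mathbb C,
\]
solves $\partial_z^2P_0=\partial_\varphi\widehat P_0$ if
\begin{equation}\label{eq:F}
F''=iF/G,\qquad G:=\sqrt{1+|F|^2}=|P_0| .
\end{equation}
We say that a smooth function of $(z,\varphi)$ \emph{decays on the left} if, for some $a>0$, it and all its derivatives are $O(e^{az})$ as $z\to-\infty$. We say that it is $O_*(z^b)$ if it and all its derivatives are $O(z^b)$ as $z\to+\infty$.

\begin{lemma}\label{lem:profile}
Equation \eqref{eq:F} has a nowhere vanishing solution which decays on the left. Writing $F'/F=m+i\kappa$, we have
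\[
z^2/G\to3\sqrt2,\qquad z\kappa\to\sqrt2\qquad(z\to+\infty).
\]
Moreover $P_0=O_*(z^2)$ and $G^{-1}=O_*(z^{-2})$.
\end{lemma}

\begin{proof}
Let $\lambda=e^{i\pi/4}$. The equation
\[
F(z)=e^{\lambda z}+\frac i\lambda\int_{-\infty}^z\sinh(\lambda(z-x))\,(G(x)^{-1}-1)F(x)\dd x
\]
has a cubic nonlinearity. It is solved by contraction on a half-line $(-\infty,z_0]$, in the space of functions that are $O(e^{z/\sqrt2})$. The solution satisfies \eqref{eq:F}, decays on the left, and extends to $\R$ because $|F''|\le1$.

Since $(|F|^2)''=2|F'|^2$, the modulus $|F|$ is positive, strictly increasing and unbounded. Thus $m>0$ and $\int^\infty m\dd z=\infty$. Equation \eqref{eq:F} gives
\begin{equation}\label{eq:riccati}
m'=\kappa^2-m^2,\qquad \kappa'=G^{-1}-2m\kappa,\qquad G'=(1-G^{-2})mG .
\end{equation}
For $u=G(\tfrac12m^2-\kappa^2)$ and $v=\tfrac32Gm\kappa-1$ we obtain
\[
u'=-(1+G^{-2})mu+2\kappa v,\qquad
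v'=-\tfrac32(\kappa u+mv)-G^{-2}m(v+1).
\]
As $-8v(v+1)\le2$, it follows that
\[
(3u^2+4v^2)'\le-2m\,(3u^2+4v^2-G^{-2}).
\]
Since $G\to\infty$ and $\int^\infty m=\infty$, both $u$ and $v$ tend to zero. Hence $Gm^2\to2\sqrt2/3$ and $\kappa/m\to1/\sqrt2$. Integrating $(\sqrt G)'=\frac12(1-G^{-2})m\sqrt G$ gives $z^2/G\to3\sqrt2$, and then $zm\to2$ and $z\kappa\to\sqrt2$. By \eqref{eq:riccati}, all derivatives of $m$ and $\kappa$ are bounded for $z\ge1$, which gives the last assertions.
\end{proof}

\subsection{The linearized equation}

Let $\Pi$ be the orthogonal projection onto $P_0^\perp$. The linearized operator is
\[
\mathcal LQ:=Q_{zz}-\partial_\varphi(G^{-1}\Pi Q).
\]
We say that an $\R^3$-valued function $h(z,\varphi)$ has \emph{degree at most $j$} if $e^{-\varphi J}h$ is a trigonometric polynomial in $\varphi$ of degree at most $j$. Thus $P_0$ has degree $0$, and a function independent of $\varphi$ has degree at most $1$.

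\begin{lemma}\label{lem:linear}
Let $j\ge1$. Suppose that $h$ has degree at most $j$, decays on the left, and is $O_*(z^{2j/3})$. Then $\mathcal LQ=h$ has a solution which has degree at most $j$, decays on the left, and is $O_*(z^{2+2j/3})$.
\end{lemma}

\begin{proof}
After complexification, it suffices to treat $h=e^{il\varphi}e^{\varphi J}h_l(z)$ with $|l|\le j$. For $Q=e^{il\varphi}e^{\varphi J}Q_l(z)$ the equation is
\begin{equation}\label{eq:mode}
Q_l''=G^{-1}(il+J)\Pi_0Q_l+h_l,
\end{equation}
where $\Pi_0$ is the projection onto $(F,1)^\perp$.

\step{Step 1: The left end.}
As $z\to-\infty$, the coefficient in \eqref{eq:mode} tends to $(il+J)\operatorname{diag}(1,1,0)$. The characteristic roots of the limiting equation are the square roots of $0$ and of $i(l\pm1)$. None has real part in $(0,1/\sqrt2)$. For $a$ in this interval, the limiting operator therefore has a bounded right inverse on functions that are $O(e^{az})$ on $(-\infty,z_0]$, with norm independent of $z_0$. Take $a$ small and $z_0$ sufficiently negative. A Neumann series gives a solution of \eqref{eq:mode} that decays on the left, and we continue it to $\R$.

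\step{Step 2: The right end.}
Let $\psi=\arg F$, so that $\psi'=\kappa$. Put $Y=z^{-2}e^{-\psi J}Q_l$ and $Z=z^{-1}e^{-\psi J}Q_l'$. Then
\begin{align*}
zY'&=Z-(2+z\kappa J)Y,\\
zZ'&=-(1+z\kappa J)Z+z^2G^{-1}(il+J)\Pi_1Y+e^{-\psi J}h_l,
\end{align*}
where $\Pi_1$ is the projection onto $(|F|,0,1)^\perp$. By Lemma~\ref{lem:profile}, this system in the variable $\log z$ has convergent coefficients. The eigenvalues $\lambda$ of its limit are the roots of
\[
\det\Bigl[(\lambda+1+\sqrt2J)(\lambda+2+\sqrt2J)-3\sqrt2\,(il+J)\operatorname{diag}(0,1,1)\Bigr]=0 .
\]
The vertical block of this matrix is $\lambda(\lambda+3)+2-3\sqrt2\,il$, and the horizontal block is
\[
\begin{pmatrix}
\lambda(\lambda+3)&-2\sqrt2\,\lambda\\
\sqrt2\,(2\lambda+3)&\lambda(\lambda+3)-3\sqrt2\,il
\end{pmatrix}.
\]
Hence an eigenvalue $\lambda=a+ib$ with $a>0$ satisfies
\[
\lambda(\lambda+3)+\omega=3\sqrt2\,il,\qquad\text{where}\quad
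\omega=2\quad\text{or}\quad\omega=8-\frac{12}{\lambda+3}.
\]
In both cases $\operatorname{Re}\omega>0$ and $b\operatorname{Im}\omega\ge0$. Real and imaginary parts give $a^2+3a\le b^2$ and $|b|(2a+3)\le3\sqrt2\,|l|$. Therefore
\[
45a^2\le(a^2+3a)(2a+3)^2\le18l^2 .
\]
All eigenvalues thus have real part at most $\sqrt{2/5}\,j<2j/3$. Gronwall's inequality, in a norm adapted to the limiting matrix, gives $(Y,Z)=O(z^{2j/3})$. Higher derivatives are estimated by differentiating \eqref{eq:mode}.
\end{proof}

\subsection{The solution ahead of the front}

The front will reach the vicinity of the free end very quickly. Ahead of it we therefore need only an asymptotic solution near $\theta=0$ and near $s=0$. Extend $n_0$ to a smooth unit field on $[0,4]$.

\begin{lemma}\label{lem:base}
There is a smooth $q:[0,2]\times[0,4]\to\R^3$ with the following properties.
\begin{enumerate}
\item[(i)] $q\ne0$ on $\{\theta=0\}\cup\{s=0\}$, $\widehat q(0,\cdot)=n_0$, and $q=e_3$ for $\theta\ge1$.
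\item[(ii)] $\Delta q-\partial_\theta\widehat q$ vanishes to infinite order on $\{\theta=0\}\cup\{s=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find formal series $n=\sum\theta^jn^{(j)}(s)$ and $\sigma=\sum\theta^j\sigma^{(j)}(s)$ with
\[
n_\theta=\Delta(\sigma n),\qquad \Delta\sigma=|\nabla n|^2\sigma,\qquad
n^{(0)}=n_0,\qquad \sigma|_{s=0}=1 .
\]
At order $j$, the second equation is a regular linear equation $f''=|n_0'|^2f+(\text{known terms})$ for $f=s\sigma^{(j)}$, with $f(0)=0$ and $f'(0)$ prescribed. It determines a smooth $\sigma^{(j)}$, and $\sigma^{(0)}>0$. The first equation then determines $n^{(j+1)}$. The series $u=|n|^2-1$ satisfies
\[
u_\theta=\sigma\Delta u+2\nabla\sigma\cdot\nabla u+2(\Delta\sigma)u,\qquad u|_{\theta=0}=0,
\]
and so vanishes. By Borel's lemma there is a smooth $q^*$ with Taylor series $\sigma n$ at $\theta=0$. Modifying it away from $\theta=0$, we arrange that $q^*=e_3$ for $\theta\ge1$ and that $q^*(\theta,0)$ never vanishes.

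Next define a formal series $\mathsf q=\sum q_j(\theta)s^j$ by
\[
q_0=q^*(\cdot,0),\qquad
(j+1)(j+2)\,q_{j+1}=\partial_\theta\bigl(\text{coefficient of $s^j$ in }\widehat{\mathsf q}\bigr).
\]
It solves $\Delta\mathsf q=\partial_\theta\widehat{\mathsf q}$. The Taylor coefficients $q_j^*(\theta)$ of $q^*$ at $s=0$ obey the same recursion, up to errors that are flat at $\theta=0$ and vanish for $\theta\ge1$. By induction, $q_j-q_j^*$ also has these two properties. If $\lambda_j\to\infty$ fast enough, the series
\[
q:=q^*+\sum_{j\ge1}(q_j-q_j^*)(\theta)\,s^j\chi(\lambda_js)
\]
converges in $C^\infty$ and satisfies (i) and (ii).
\end{proof}

\subsection{The moving front}

\begin{proof}[Proof of Proposition~\ref{prop:front}]
Fix an integer $N\ge60(A+1)$. The front has width $\delta$ and stops at distance $\rho=\delta^\gamma$ from the free end. The exponent $\gamma\in(0,1/4]$ will be chosen in terms of $N$, after which $\delta\to0$. In factors of the form $\rho^{-C}$, the exponent $C$ depends only on $N$.

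\step{Step 1: Coordinates attached to the front.}
The position of the front is
\[
S(\theta):=\rho+(3-\rho)\bigl(\chi(\theta/\rho)+\chi(2-\theta)\bigr).
\]
Thus $S(0)=S(2)=3$, and $S=\rho$ on $[\rho,1]$. The region $\{s\le S(\theta)\}$ is contained in $\{\theta\le\rho\}\cup\{s\le\rho\}\cup\{\theta\ge1\}$. Put $p^0:=sq$. By Lemma~\ref{lem:base},
\begin{equation}\label{eq:baseres}
|q|\ge c>0,\qquad \Res[p^0]=O(\delta^\infty)\quad\text{with all derivatives, on }\{s\le S(\theta)\}.
\end{equation}

Write $p^0(\theta,S(\theta))=b(\theta)\nu(\theta)$ with $|\nu|=1$, so that $b\ge c\rho$. Let $R(\theta)\in SO(3)$ solve $R'=(\nu'\nu^{\mathsf T}-\nu\nu'^{\mathsf T})R$ with $R(0)e_3=\nu(0)$. Then $Re_3=\nu$. Set
\[
z=\frac{s-S(\theta)}\delta,\qquad \varphi=\frac1{\delta^2}\int_0^\theta b .
\]
For $p=bR\,P(z,\varphi,\theta)$, the chain rule gives $\Res[p]=\delta^{-2}bR\,\E(P)$, where
\[
\E(P):=P_{zz}-\Bigl(\partial_\varphi-\delta\,\frac{S'}b\,\partial_z+\frac{\delta^2}b\,(\partial_\theta+R^{-1}R')\Bigr)\widehat P .
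\]

We now regard $\delta$ as a formal variable, with $S,b,R$ fixed, and write $[\,\cdot\,]_j$ for the coefficient of $\delta^j$. The Taylor series of $b^{-1}R^{-1}p^0$ at the front is
\[
\mathcal T=\sum_{j\ge0}\delta^jz^jt_j(\theta),\qquad
t_j=\frac1{j!\,b}R^{-1}\partial_s^jp^0(\theta,S(\theta)),\qquad t_0=e_3 .
\]
We have $[\E(\mathcal T)]_0=[\E(\mathcal T)]_1=0$ and
\begin{equation}\label{eq:ET}
[\E(\mathcal T)]_{j+2}=\frac{z^j}{j!\,b}R^{-1}\bigl(\partial_s^j\Res[p^0]\bigr)(\theta,S(\theta)).
\end{equation}
By \emph{parameters} we mean $b^{-1}$, $S'$, the entries of $R^{-1}R'$ and of $t_j$ for $j\ge1$, and their $\theta$-derivatives. Only finitely many will occur, and they are $O(\rho^{-C})$.

\step{Step 2: The expansion.}
Starting from the rotating profile $P_0$, we construct
\[
P_j=\chi(z)z^jt_j+Q_j,\qquad 1\le j\le N,
\]
such that $P:=\sum_{j=0}^N\delta^jP_j$ satisfies
\begin{equation}\label{eq:hierarchy}
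[\E(P)]_j=\chi(z)\,[\E(\mathcal T)]_j,\qquad 0\le j\le N .
\end{equation}
Each $Q_j$ will be a polynomial in the parameters. Its coefficients will be fixed functions of $(z,\varphi)$ which have degree at most $j$, decay on the left, and are $O_*(z^{2+2j/3})$.

For $j=0$, \eqref{eq:hierarchy} is the equation for $P_0$. For $j\ge1$ it reads $\mathcal LQ_j=h_j$, where
\[
h_j:=\chi[\E(\mathcal T)]_j-\Bigl[\E\Bigl(\sum_{i<j}\delta^iP_i+\delta^j\chi z^jt_j\Bigr)\Bigr]_j
\]
is a polynomial in the parameters. We check the hypotheses of Lemma~\ref{lem:linear}.

Let $\Phi(p)=\widehat p$. The coefficient $[\widehat P]_i$ is a linear combination of terms
\[
D^a\Phi(P_0)[P_{i_1},\dots,P_{i_a}],\qquad i_1+\dots+i_a=i .
\]
Since $\Phi$ commutes with rotations, each term has degree at most $i$. Since $D^a\Phi(P_0)=O_*(z^{-2a})$, each is $O_*(z^{2i/3})$. The derivatives $\partial_z,\partial_\varphi,\partial_\theta$ preserve both properties. The matrix $R^{-1}R'$ acts as the cross product with a vector independent of $\varphi$. It raises the degree by at most one, and it comes with the factor $\delta^2$. Hence $h_j$ has degree at most $j$ and is $O_*(z^{2j/3})$.

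For $z\le0$ we have $\chi=1$, and $P_i-z^it_i$ decays on the left for $0\le i<j$. Thus the two terms defining $h_j$ cancel up to a function that decays on the left.

These statements hold for arbitrary values of the parameters, and hence for each coefficient of the polynomial $h_j$. Applying Lemma~\ref{lem:linear} to each coefficient defines $Q_j$.

\step{Step 3: The remainder.}
We use $P$ in the region $-2\delta^{-1/2}\le z\le2/\delta$. Write $\mathcal O(\delta^a)$ for a function which, together with its derivatives of order at most $12$ in $(z,\varphi,\theta)$, is $O(\rho^{-C}\delta^a)$. We choose $\gamma$ so small that the finitely many factors $\rho^{-C}$ in this proof are at most $\delta^{-1/6}$.

By Step~2,
\[
\delta^jP_j/G=\mathcal O(\delta^{j/3}),\qquad \delta^j[\widehat P]_j=\mathcal O(\delta^{j/3}).
\]
This is where it matters that the slope $2/3$ in Lemma~\ref{lem:linear} is less than one. In particular $|P|\ge G/2$ for small $\delta$. Taylor's formula for $\Phi$ at $P_0/G$ gives
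\[
\widehat P=\sum_{j\le N}\delta^j[\widehat P]_j+\mathcal O(\delta^{N/3}).
\]
Using \eqref{eq:hierarchy}, \eqref{eq:ET} and \eqref{eq:baseres}, we conclude that
\begin{equation}\label{eq:EP}
\E(P)=\chi\sum_{j\le N}\delta^j[\E(\mathcal T)]_j+\mathcal O(\delta^{N/3})=\mathcal O(\delta^{N/3}).
\end{equation}

\step{Step 4: Gluing.}
For $(\theta,s)\in[0,2]^2$, define
\[
p:=\chi(2+\sqrt\delta\,z)\,p^0+\bigl(1-\chi(2+\sqrt\delta\,z)\bigr)\,bRP,
\qquad \tilde\sigma:=|p|/s,\qquad \tilde n:=\widehat p .
\]
For $s\le\rho/2$ we have $p=sq$, so both functions are smooth at $s=0$. In the transition zone $-2\le\sqrt\delta\,z\le-1$, Taylor's formula and the decay of $P_0-e_3$ and of the $Q_j$ give
\[
b^{-1}R^{-1}p^0-P=\mathcal O(\delta^{N/2}).
\]
Hence \eqref{eq:EP} also holds there for the glued function. To the left of this zone, \eqref{eq:baseres} applies.

We have $G=O(\delta^{-2})$, and each derivative in $(\theta,s)$ costs at most a factor $\delta^{-2}\rho^{-C}$. For small $\delta$, therefore,
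\[
\tilde\sigma\ge\delta,\qquad \|(\tilde n,\tilde\sigma)\|_{C^8}\le\delta^{-20},\qquad
\|\Res[p]\|_{C^8}\le\delta^{N/3-20}.
\]
Since $\Res[p]=\Delta(\tilde\sigma\tilde n)-\tilde n_\theta$, this is \eqref{eq:approx} with $\Lambda=\delta^{-20}$. At $\theta=0$ and $\theta=2$ the front is at $s=3$, so $p=p^0$ on $[0,2]$. Thus $\tilde n(0)=n_0$ and $\tilde n(2)=e_3$.
\end{proof}

\section{Proof of the stability proposition}\label{sec:shadow}

The proof rests on the identity
\begin{equation}\label{eq:monotone}
2(\sigma n-\tilde\sigma\tilde n)\cdot(n-\tilde n)=(\sigma+\tilde\sigma)|n-\tilde n|^2,\qquad |n|=|\tilde n|=1 .
\end{equation}
It gives an estimate in a negative Sobolev norm that does not involve derivatives of the approximate solution.

\begin{proof}[Proof of Proposition~\ref{prop:shadow}]
Write $a\lessapprox b$ if $a\le\Lambda^Cb$ for large $\Lambda$, with an absolute constant $C$. These constants do not depend on $A$, which is taken large compared with all of them.

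\step{Step 1: Extension to $\R^4$.}
Compose $\tilde n$ and $\tilde\sigma$ with a smooth map $[0,\infty)\to[0,2]$ in the variable $s$, equal to the identity for $s\le3/2$ and constant for $s\ge2$. They are now defined on $\R^4$. Fix a smooth radial function $0\le V\le1$, equal to $0$ for $s\le3/2$ and to $1$ for $s\ge2$, and set $L:=\Delta-V$. The form of $-L$ is coercive on $H^1(\R^4)$. Hence
\[
\langle u,v\rangle_*:=\langle(-L)^{-1}u,v\rangle_{L^2}
\]
is an inner product, with $\|u\|_*\le C\|u\|_0$.

Let $\omega=\chi(2s-2)$, and decompose
\[
\varepsilon\tilde n_{\theta\theta}+\tilde n_\theta-L(\tilde\sigma\tilde n)=f+g,
\]
where $f$ is the left side multiplied by $\omega$. Then $\|f\|_4+\|f_\theta\|_4\lessapprox\varepsilon$, $\|g\|_{C^6}\lessapprox1$, and $g=0$ on $B$. We solve on $\R^4$ the system
\begin{equation}\label{eq:extended}
\varepsilon n_{\theta\theta}+n_\theta=L(\sigma n)+g,\qquad
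(L-|\nabla n|^2)\sigma=-\varepsilon|n_\theta|^2-n\cdot g .
\end{equation}
For $v=n-\tilde n$ and $\varsigma=\sigma-\tilde\sigma$, it becomes
\begin{align}
\varepsilon v_{\theta\theta}+v_\theta&=L(\sigma n-\tilde\sigma\tilde n)-f=\sigma\Delta v+h,\label{eq:v}\\
(L-|\nabla n|^2)\varsigma&=(|\nabla n|^2-|\nabla\tilde n|^2)\tilde\sigma-\varepsilon(|n_\theta|^2-|\tilde n_\theta|^2)-v\cdot g+\tilde n\cdot f,\label{eq:varsigma}
\end{align}
where $h=2\nabla\sigma\cdot\nabla v+(L\sigma)v+L(\varsigma\tilde n)-f$. Extend $n_1$ to $[0,2]$, orthogonally to $\tilde n(0)$ and with $\|n_1\|_{C^4}\lessapprox1$. We prescribe
\[
v(0)=0,\qquad v_\theta(0)=\omega\,(n_1-\tilde n_\theta(0)).
\]

\step{Step 2: Local existence.}
Set $D^2:=\|v\|_5^2+\varepsilon\|v_\theta\|_4^2$, so that $D(0)^2\lessapprox\varepsilon$. We work under the bootstrap assumption
\begin{equation}\label{eq:boot}
D^2\le\varepsilon^{1/2}.
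\end{equation}
The operator $-L+|\nabla n|^2$ is coercive, and $H^j(\R^4)$ is an algebra for $j\ge3$. Elliptic regularity in \eqref{eq:varsigma} therefore gives
\begin{equation}\label{eq:h}
\|\varsigma\|_6+\|h\|_4\lessapprox D+\varepsilon,\qquad\text{and so}\qquad \sigma\ge(2\Lambda)^{-1}.
\end{equation}
In the same way, for $j=4,5$, the pair $(\varsigma,h)\in H^{j+1}\times H^{j-1}$ is a smooth function of $(\theta,v,v_\theta)\in[0,2]\times\HH^j(\R^4)$, Lipschitz on bounded sets. The usual iteration for quasilinear wave equations (cf.\ \cite{HKM}) thus applies to \eqref{eq:v}. The iterates are bounded in $\HH^5$, Lipschitz in time with values in $\HH^4$, and contract in $\HH^4$. We obtain a solution that is continuous in $\HH^5(\R^4)$ and can be continued as long as \eqref{eq:boot} holds.

By \eqref{eq:extended}, the function $u=|n|^2-1$ solves
\[
\varepsilon u_{\theta\theta}+u_\theta=\sigma\Delta u+2\nabla\sigma\cdot\nabla u+2(L\sigma)u
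\]
with zero data. Hence $|n|=1$, and the restriction of $(n,\sigma)$ to $B$ is a regular solution of \eqref{eq:damped}.

Equation \eqref{eq:v} gives $\|\varepsilon v_{\theta\theta}\|_3\lessapprox1+\|v_\theta\|_4$. Differentiating \eqref{eq:varsigma} and estimating $\varsigma_\theta$ in $H^3\subset L^\infty$, we find
\begin{equation}\label{eq:sigmatheta}
\|\sigma_\theta\|_{L^\infty}\lessapprox1+\|v_\theta\|_4^2 .
\end{equation}

\step{Step 3: Three energy estimates.}
Define
\begin{gather*}
E_1=\varepsilon\|v_\theta\|_4^2+\sum_{|\alpha|\le4}\int\sigma|\nabla\partial^\alpha v|^2\dd\xi,\\
E_2=\|v\|_4^2+2\varepsilon\langle v_\theta,v\rangle_{H^4},\qquad
E_3=\|v\|_*^2+2\varepsilon\langle v_\theta,v\rangle_* .
\end{gather*}
The $H^4$ inner product of \eqref{eq:v} with $2v_\theta$, together with \eqref{eq:h} and \eqref{eq:sigmatheta}, gives
\[
E_1'+2\|v_\theta\|_4^2\lessapprox(D+\varepsilon)\|v_\theta\|_4+(1+\|v_\theta\|_4^2)\|v\|_5^2 .
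\]
The $H^4$ inner product with $2v$ gives
\[
E_2'+\Lambda^{-1}\|v\|_5^2\lessapprox\varepsilon\|v_\theta\|_4^2+(D+\varepsilon)\|v\|_4 .
\]
The $*$ inner product with $2v$, together with \eqref{eq:monotone}, gives
\[
E_3'+\int(\sigma+\tilde\sigma)|v|^2\dd\xi=2\varepsilon\|v_\theta\|_*^2-2\langle f,v\rangle_* .
\]
Now use \eqref{eq:boot}, Young's inequality and $\|v\|_4\le C\|v\|_5^{4/5}\|v\|_0^{1/5}$. For an absolute constant $C_0$, we obtain
\begin{align*}
E_1'+\|v_\theta\|_4^2&\le\Lambda^{C_0}\bigl(\|v\|_5^2+\varepsilon^2\bigr),\\
E_2'+(2\Lambda)^{-1}\|v\|_5^2&\le\Lambda^{C_0}\bigl(\|v\|_0^2+\varepsilon\|v_\theta\|_4^2+\varepsilon^2\bigr),\\
E_3'+\Lambda^{-1}\|v\|_0^2&\le\Lambda^{C_0}\bigl(\varepsilon\|v_\theta\|_4^2+\varepsilon^2\bigr).
\end{align*}

\step{Step 4: Conclusion.}
Let $E=E_1+2\Lambda^{C_0+1}E_2+2\Lambda^{2C_0+2}E_3$. When the last three inequalities are added with these weights, the terms $\|v\|_5^2$ and $\|v\|_0^2$ cancel. The terms $\varepsilon\|v_\theta\|_4^2$ are absorbed, since $A$ is large. Thus $E'\lessapprox\varepsilon^2$, while $E(0)\lessapprox\varepsilon$. Moreover,
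\[
E_2\ge\tfrac12\|v\|_4^2-2\varepsilon^2\|v_\theta\|_4^2,\qquad E_3\ge-C\varepsilon^2\|v_\theta\|_0^2,
\]
so that $D^2\lessapprox E\lessapprox\varepsilon$. This strictly improves \eqref{eq:boot}. The solution therefore exists on $[0,2]$, and $D(2)\le\Lambda^{-1}$.
\end{proof}

\appendix

\section{Local control and the lower time obstruction}\label{app:local}

Fix $T>4$ and $R_0\in(2,T/2)$. Let $\mathsf E$ be an extension operator for radial functions, bounded from $H^j(B)$ to $H^j(\R^4)$ for $j\le6$, whose values are supported in $\{r<R_0\}$. For small $\eta\ge0$, let $\K_\eta$ be the set of radial functions $\sigma$ on $[0,T]\times B$ with
\[
\|\sigma(t)-1\|_{H^6(B)}\le\eta,\qquad \|\sigma(t)-\sigma(t')\|_{H^5(B)}\le\eta|t-t'| .
\]
It is convex and compact in $C([0,T];H^5(B))$. We extend $\sigma\in\K_\eta$ to $\R^4$ as $1+\mathsf E(\sigma-1)$. By the standard energy estimates, the scalar equation
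\begin{equation}\label{eq:lin}
w_{tt}=\Delta(\sigma w)
\end{equation}
is well posed in $\HH^4(\R^4)$ and $\HH^5(\R^4)$, uniformly for $\sigma\in\K_\eta$.

\subsection{The linear control problem}

\begin{lemma}\label{lem:escape}
If $w$ solves \eqref{eq:lin} with initial data $W$ supported in $\{r\le R_0\}$, then
\[
\|(w,w_t)(T)|_B\|_{\HH^5}^2\le C\|W\|_{\HH^5(\R^4)}\bigl(\eta\|W\|_{\HH^5(\R^4)}+\|W\|_{\HH^4(\R^4)}\bigr).
\]
\end{lemma}

\begin{proof}
Normalize $\|W\|_{\HH^5(\R^4)}=1$ and put $\mu=\eta+\|W\|_{\HH^4(\R^4)}$. The function $u=\Delta^2w$ has bounded energy and satisfies
\[
\|u\|_0\le C\mu,\qquad \|u_{tt}-\sigma\Delta u\|_0\le C\eta .
\]
Choose $\phi\in C_c^\infty(\R)$ with $\phi\ge0$, $\phi=0$ on $[-R_0,R_0]$, and $\phi=1$ on $[T-R_0,T+R_0]$. Set
\[
a=\tfrac12\bigl(\phi(t+r)+\phi(t-r)\bigr),\qquad d=\tfrac12\bigl(\phi(t+r)-\phi(t-r)\bigr).
\]
Then $a_t=d_r$ and $a_r=d_t$, and both $a$ and $d/r$ are smooth in $(t,\xi)$. Multiplying the equation for $u$ by $au_t+du_r$ gives
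\[
\frac{\mathrm d}{\mathrm dt}\int\Bigl(\frac a2(u_t^2+\sigma u_r^2)+d\,u_tu_r\Bigr)\dd\xi
=\frac32\int\frac dr\,(u_r^2-u_t^2)\dd\xi+O(\eta).
\]
Multiplying it instead by $(d/r)u$ shows that the time integral of the right side is $O(\mu)$. Both identities are justified by approximation with smoother data and sources.

The integral on the left vanishes at $t=0$. At $t=T$ it equals
\[
\frac14\int\bigl(\phi(T+r)(u_t+u_r)^2+\phi(T-r)(u_t-u_r)^2\bigr)\dd\xi+O(\eta).
\]
Hence the energy of $u(T)$ in $\{r<R_0\}$ is $O(\mu)$. Interior elliptic regularity for $\Delta^2$ completes the proof.
\end{proof}

Let $\mathcal Y=\HH^5\times\HH^5\times\R^2$. For a solution of \eqref{eq:lin}, set
\[
\mathcal B_\sigma w:=\Bigl((w,w_t)(0)|_B,\ (w,w_t)(T)|_B,\ \int_0^T(1,t)\,(\sigma w)(t,0)\dd t\Bigr)\in\mathcal Y .
\]

\begin{lemma}\label{lem:lincontrol}
For sufficiently small $\eta>0$, every $\sigma\in\K_\eta$ and every $Y\in\mathcal Y$, there is a solution $w^\sigma$ of \eqref{eq:lin} with
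\[
\mathcal B_\sigma w^\sigma=Y,\qquad \sup_t\|(w^\sigma,w_t^\sigma)\|_{\HH^5(\R^4)}\le C\|Y\| .
\]
For fixed $Y$, the map $\sigma\mapsto(w^\sigma,w^\sigma_t)$ is continuous from $\K_\eta$ to $C([0,T];\HH^4(\R^4))$.
\end{lemma}

\begin{proof}
For $Z=(Z_0,Z_T,c)\in\mathcal Y$, let $\mathcal S_\sigma Z$ be the sum of the solution with data $\mathsf EZ_0$ at time $0$ and the solution with data $\mathsf EZ_T$ at time $T$. Lemma~\ref{lem:escape}, its time reverse and Rellich's theorem show that $\mathcal B_1\mathcal S_1$ is the identity plus a compact operator. Its range is thus closed and of finite codimension.

\step{Step 1: The case $\sigma=1$.}
We claim that the vectors $\mathcal B_1w$, for smooth radial free waves $w$, are dense in $\mathcal Y$. A functional annihilating them is given by radial distributions $f_0,g_0,f_T,g_T$ supported in $\overline B$ and numbers $c_0,c_1$. Test it on the spherical mean of $e^{i\lambda(t+\xi_1)}$. This gives, for all real $\lambda$,
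\[
(F_0+i\lambda G_0)+e^{i\lambda T}(F_T+i\lambda G_T)+\int_0^T(c_0+c_1t)e^{i\lambda t}\dd t=0,
\]
where $F_0(\lambda)=\langle f_0,e^{i\lambda\xi_1}\rangle$, and similarly for the others. The three terms are Fourier transforms of distributions supported in $[-2,2]$, $[T-2,T+2]$ and $[0,T]$. Only the third is present on $(2,T-2)$, so $c_0=c_1=0$. The first two have disjoint supports and therefore vanish separately. Since $F_0,G_0,F_T,G_T$ are even, they are all zero, and so are the four radial distributions. This proves the claim.

Choose finitely many smooth free waves whose images span a complement of the range of $\mathcal B_1\mathcal S_1$. By finite propagation speed, their initial data can be taken compactly supported. Extend $\mathcal S_\sigma$ to $\mathcal Y\times\R^M$ by adding linear combinations of the solutions of \eqref{eq:lin} with these $M$ initial data. Then $\mathcal A_\sigma:=\mathcal B_\sigma\mathcal S_\sigma$ is onto for $\sigma=1$. Let $\mathcal R$ be a bounded right inverse of $\mathcal A_1$.

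\step{Step 2: Perturbation.}
We claim that $\|\mathcal A_\sigma-\mathcal A_1\|\to0$ uniformly on $\K_\eta$ as $\eta\to0$. It suffices to show that $(\mathcal A_{\sigma_j}-\mathcal A_1)Z^j\to0$ whenever $\sigma_j\in\K_{\eta_j}$, $\eta_j\to0$, and $Z^j\rightharpoonup Z$ weakly.

For smooth $Z$, the energy estimate gives $\|(\mathcal A_{\sigma_j}-\mathcal A_1)Z\|\le C_Z\eta_j$. By density, $(\mathcal A_{\sigma_j}-\mathcal A_1)Z\to0$ for every $Z$. The Cauchy data in $Z^j-Z$ are bounded in $\HH^5$ and tend to zero in $\HH^4$. In $(\mathcal A_{\sigma_j}-\mathcal A_1)(Z^j-Z)$ the identity terms cancel, the propagated Cauchy data tend to zero by Lemma~\ref{lem:escape}, and the integrals tend to zero by the $\HH^4$ estimate. This proves the claim.

For small $\eta$ we have $\|\mathcal A_\sigma\mathcal R-I\|\le1/2$, and we set
\[
w^\sigma:=\mathcal S_\sigma\mathcal R(\mathcal A_\sigma\mathcal R)^{-1}Y .
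\]

\step{Step 3: Continuity.}
Let $\sigma_j\to\sigma$ in $\K_\eta$. Along a subsequence, $(\mathcal A_{\sigma_j}\mathcal R)^{-1}Y$ converges weakly to some $Y'$. The corresponding Cauchy data converge strongly in $\HH^4(\R^4)$. By the energy estimate, $w^{\sigma_j}\to\mathcal S_\sigma\mathcal RY'$ in $C([0,T];\HH^4(\R^4))$. Hence $\mathcal A_\sigma\mathcal RY'=Y$, and the limit is $w^\sigma$.
\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $j\in\{4,5\}$. A small $\R^2$-valued pair $W=(w,w_t)\in\HH^j$ determines $(n,n_t)$ through $n=(w,\sqrt{1-|w|^2})$. The map
\[
\sigma\longmapsto\bigl(\Delta\sigma,\ (\sigma+\sigma_r)|_{r=2}\bigr)
\]
is an isomorphism from $H^{j+1}_{\rm rad}(B)$ onto $H^{j-1}_{\rm rad}(B)\times\R$. The linear problem \eqref{eq:tension}, \eqref{eq:robin} for $\sigma$ is a small perturbation of it, and depends smoothly on $W$. It therefore has a unique solution $\Sigma(W)$, where $\Sigma:\HH^j\to H^{j+1}(B)$ is smooth near zero and $\Sigma(0)=1$.

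Fix $\eta$ as in Lemma~\ref{lem:lincontrol}. For $\sigma\in\K_\eta$, apply that lemma to each component of $(W_0,W_T,\alpha,\beta)$, and let $W^\sigma$ be the restriction of $(w^\sigma,w^\sigma_t)$ to $B$. Then
\[
\|W^\sigma(t)\|_{\HH^5}+\|\partial_tW^\sigma(t)\|_{\HH^4}\le C\delta .
\]
For small $\delta$, the map $\sigma\mapsto\Sigma(W^\sigma)$ sends $\K_\eta$ continuously into itself. By Schauder's theorem it has a fixed point, which satisfies \eqref{eq:sigma-class} and $\|\sigma-1\|_{H^6(B)}\le C\delta$.

At this fixed point, the horizontal components of $n_{tt}-\Delta(\sigma n)$ vanish by \eqref{eq:lin}. Its scalar product with $n$ vanishes by \eqref{eq:tension}. Since $n\cdot e_3>0$, equation \eqref{eq:n} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
\emph{\textbf{Sufficiency.}}
By \eqref{eq:y}, the horizontal part $y_h$ of $y$ satisfies
\[
y_h'(T)=y_h'(0)+\alpha,\qquad y_h(T)=y_h(0)+Ty_h'(0)+T\alpha-\beta .
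\]
Proposition~\ref{prop:local} therefore gives the prescribed final values to $n$, $n_t$, $y_h$ and $y_h'$. By \eqref{eq:U} and \eqref{eq:robin}, $U''\cdot e_3=0$, so $U\cdot e_3\equiv0$. Since $y=U-\int_0^1n\dd s$, the vertical components of $y(T)$ and $y'(T)$ are also the prescribed ones.

\step{Necessity.}
Let $c^2=\sup\sigma$, and suppose that $cT\le4$. The horizontal part $w$ of $n$ solves the linear equation \eqref{eq:lin} on $B$, with zero Cauchy data at $t=0$ and at $t=T$. The local energy inequality shows that $w=0$ in the two cones
\[
\{r\le2-ct\}\qquad\text{and}\qquad\{r\le2-c(T-t)\}.
\]
They cover the axis $r=0$. By \eqref{eq:y}, $y_h''=0$, so the horizontal displacement is zero.
\end{proof}

\section{Uniqueness of the controlled motion}\label{app:unique}

\begin{proposition}
Two trajectories with the same initial state and the same control coincide.
\end{proposition}

\begin{proof}
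It suffices to work on an interval on which both are regular. Let $v$ and $\varsigma$ be the differences of the two functions $n$ and of the two functions $\sigma$. Put $E=\|v\|_{H^1(B)}^2+\|v_t\|_{L^2(B)}^2$. With $a=U''+e_3$, equation \eqref{eq:U} says that both solutions satisfy
\[
\sigma+\sigma_r=a\cdot n,\qquad \sigma n_r=a-(a\cdot n)n\qquad\text{at }r=2 .
\]
The first condition and \eqref{eq:tension} form a coercive Robin problem, so $\|\varsigma\|_{H^2(B)}^2\le CE$. The second condition and \eqref{eq:n} then give
\[
\bigl|v_r|_{r=2}\bigr|^2+\|v_{tt}-\sigma\Delta v\|_{L^2(B)}^2\le CE .
\]
Multiply $v_{tt}-\sigma\Delta v$ by $v_t-crv_r$, where $0<2c<\inf\sqrt\sigma$. After adding $\|v\|_{L^2(B)}^2$, the resulting energy is equivalent to $E$. The boundary contribution to its derivative is a positive multiple of
\[
\sigma v_r\cdot v_t-c\,(|v_t|^2+\sigma|v_r|^2)\le C|v_r|^2\le CE,
\]
and the interior terms are $O(E)$. Gronwall's inequality gives $E\equiv0$. Since the upper ends agree, the trajectories coincide.
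\end{proof}

\begin{thebibliography}{99}
\bibitem{Coron} J.-M. Coron, On the controllability of 2-D incompressible perfect fluids, J. Math. Pures Appl. \textbf{75} (1996), 155--188.

\bibitem{dMS} P. de Mottoni and M. Schatzman, Geometrical evolution of developed interfaces, Trans. Amer. Math. Soc. \textbf{347} (1995), 1533--1589.

\bibitem{Glass} O. Glass, Exact boundary controllability of 3-D Euler equation, ESAIM Control Optim. Calc. Var. \textbf{5} (2000), 1--44.

\bibitem{HKM} T.~J.~R. Hughes, T. Kato, and J.~E. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, Arch. Rational Mech. Anal. \textbf{63} (1977), 273--294.

\bibitem{IT1} T. Iguchi and M. Takayama, A priori estimates for solutions to equations of motion of an inextensible hanging string, Math. Ann. \textbf{390} (2024), 1919--1971.

\bibitem{IT2} T. Iguchi and M. Takayama, Well-posedness of the initial boundary value problem for the motion of an inextensible hanging string, arXiv:2502.16904.

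\bibitem{KW} T. Kn\"uppel and F. Woittennek, Control design for quasi-linear hyperbolic systems with an application to the heavy rope, IEEE Trans. Automat. Control \textbf{60} (2015), 5--18.

\bibitem{Kolodner} I.~I. Kolodner, Heavy rotating string---a nonlinear eigenvalue problem, Comm. Pure Appl. Math. \textbf{8} (1955), 395--408.

\bibitem{Krstic} M. Krstic, The heavy chain PDE: rapid stabilization by backstepping, arXiv:2609.14947.

\bibitem{LiYu} T. Li and L. Yu, Contr\^olabilit\'e exacte fronti\`ere pour les \'equations des ondes quasi lin\'eaires unidimensionnelles, C. R. Acad. Sci. Paris S\'er. I \textbf{337} (2003), 271--276.

\bibitem{Murray} R.~M. Murray, Trajectory generation for a towed cable system using differential flatness, Proc. IFAC World Congress, San Francisco, 1996, 395--400.

\bibitem{PR} N. Petit and P. Rouchon, Flatness of heavy chain systems, SIAM J. Control Optim. \textbf{40} (2001), 475--495.

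\bibitem{Pham} H. Pham and Q.-C. Pham, Robotic manipulation of a rotating chain, arXiv:1604.01507.

\bibitem{Preston} S.~C. Preston, The motion of whips and chains, J. Differential Equations \textbf{251} (2011), 504--550.

\bibitem{Rapuano} A. Rapuano, Y. Shen, F. Califano, C. Gabellieri, and A. Franchi, Nonlinear predictive control of the continuum and hybrid dynamics of a suspended deformable cable for aerial pick and place, arXiv:2602.17199.

\bibitem{Russell} D.~L. Russell, A unified boundary controllability theory for hyperbolic and parabolic partial differential equations, Stud. Appl. Math. \textbf{52} (1973), 189--211.

\bibitem{SV} W. Shi and D. Vorotnikov, The gradient flow of the potential energy on the space of arcs, arXiv:1702.00747.

\bibitem{TZN} A. Thess, O. Zikanov, and A. Nepomnyashchy, Finite-time singularity in the vortex dynamics of a string, Phys. Rev. E \textbf{59} (1999), 3637--3640.

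\bibitem{ZhouLei} Y. Zhou and Z. Lei, Local exact boundary controllability for nonlinear wave equations, SIAM J. Control Optim. \textbf{46} (2007), 1022--1051.
\end{thebibliography}
\end{document}
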